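\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}

\title[A Poisson law for random lattices]{A Poisson law for random lattices in sets of exponential volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of pairs $\pm v$ of vectors of a random $n$-dimensional lattice in any symmetric set of volume at most $(e/2-\varepsilon)^n$ is close to a Poisson variable in total variation. The constant $e/2$ is best possible.
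\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

The basic result on the statistics of random lattices of large dimension is Rogers' Poisson law. Let $L\subset\R^n$ be a lattice of covolume one, chosen according to the $\mathrm{SL}_n(\R)$-invariant probability measure. By a \emph{symmetric set} we mean a Borel set $A=-A$ of finite volume $V$, and we write $N_A$ for the number of pairs $\pm v$ of non-zero vectors of $L$ in $A$. Rogers \cite{Rog56} proved that
\begin{equation}\label{rogerslaw}
\PP(N_A=m)\longrightarrow e^{-V/2}\frac{(V/2)^m}{m!}
\end{equation}
for fixed $V$ and $m$, as $n\to\infty$ (see S\"odergren \cite{Sod} for the corresponding statement about the lengths of the vectors).

It is natural to ask how fast $V$ may grow in this law. Dilating a set by a fixed factor changes its volume exponentially, so one would like to reach exponential volumes. We measure the error by
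$$\Delta(A):=\sum_{m\geq0}\Big|\PP(N_A=m)-e^{-V/2}\frac{(V/2)^m}{m!}\Big|,$$
which is twice the total variation distance. Schmidt \cite{Sch} used a sieve to evaluate $\PP(N_A=0)$ for $V$ up to a small multiple of $n$, and Kim \cite{Kim} developed this sieve to study the other statistics in sets of volume $O(n)$. Recently Klartag \cite{Kla} compared the whole restriction of $L$ to a set with a Poisson point process. In total variation, such a comparison cannot go beyond volume $O(n)$, because any $n+1$ lattice vectors are linearly dependent over $\mathbb Q$.

For larger sets, Str\"ombergsson and S\"odergren \cite{SS1} proved a central limit theorem when $V\to\infty$ and $V=e^{o(n)}$. They also found the optimal $c_k$ such that the $k$-th moment for a ball is asymptotically Gaussian whenever $V\ll e^{cn}$ with $c<c_k$. Since $c_k\to0$, the moments of $N_A$ do not all match those of the Poisson law at any exponential volume. Moreover, a central limit theorem describes $N_A$ only at the scale $\sqrt V$. It does not bound $\Delta(A)$, and it does not determine, for instance, the distribution of the parity of $N_A$.\\

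We prove that Rogers' law holds in total variation in an exponential range, with no assumption on the shape of the set.

\begin{thm}\label{thm1}
There is an absolute constant $c>0$ with the following property. If $0<\varepsilon<1/4$ and $A\subset\R^n$ is a symmetric set of volume $V\leq(e/2-\varepsilon)^n$, then
$$\Delta(A)\ll_\varepsilon\exp(-cn^{1/3}).$$
\end{thm}

We do not claim that the error term is optimal; in the range of Schmidt's sieve, for example, the sieve gives an exponentially small error for $\PP(N_A=0)$. The base $e/2$, on the other hand, cannot be increased.

\begin{thm}\label{thm2}
Let $\varepsilon>0$ and let $A_n\subset\R^n$ be a ball centered at the origin, of volume at least $(e/2+\varepsilon)^n$. Then $\liminf_{n\to\infty}\Delta(A_n)>0$.
\end{thm}

One part of Theorem \ref{thm1} survives beyond the threshold: $N_A$ is equidistributed in residue classes, however large the set is.

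\begin{thm}\label{thm3}
Let $0<\varepsilon<1/4$, let $A\subset\R^n$ be a symmetric set of volume $V$, and let $q\geq2$ be an integer with $nq^2\leq\min\big(V,(e/2-\varepsilon)^n\big)$. Then, for an absolute constant $c>0$,
$$\sum_{a\bmod q}\Big|\PP(N_A\equiv a\bmod q)-\frac1q\Big|\ll_\varepsilon\exp(-cn^{1/3}).$$
\end{thm}

Theorems \ref{thm1} and \ref{thm3} follow from two propositions. From now on $\varepsilon$ is fixed, $n$ is large in terms of $\varepsilon$, and
$$V_0:=(e/2-\varepsilon)^n.$$
The letter $c$ denotes a positive absolute constant, which may change from line to line. We write
$$Sf:=\sum_{v\in L\setminus\{0\}}f(v),\qquad \widehat f(\xi):=\int_{\R^n}f(x)e^{-2\pi ix\cdot\xi}\,dx,$$
so that $N_A=\frac12S\one_A$. For a function $u$ on $\R/2\pi\Z$, which we identify with $[-\pi,\pi]$, let $\|u\|_*$ be the sum of the absolute values of its Fourier coefficients. Then
$$\Delta(A)=\|\phi-\psi\|_*,\qquad\phi(\theta):=\E e^{i\theta N_A},\qquad\psi(\theta):=\exp\Big(\frac V2(e^{i\theta}-1)\Big).$$
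We treat low and high frequencies $\theta$ separately. The first proposition covers the low frequencies.

\begin{prop}\label{prop1}
There is an absolute constant $0<c_0<1$ such that the following holds with $K:=c_0n^{1/3}$. Let $h:\R^n\to\{0,1,-1\}$ be an even Borel function with $U:=\vol\{h\neq0\}\leq V_0$. If $|\theta|\leq\pi$ and $\theta^2U\leq K$, then
$$\bigg|\E e^{i\theta Sh/2}-\exp\Big(\frac12\int_{\R^n}(e^{i\theta h(x)}-1)\,dx\Big)\bigg|\leq e^{-K}.$$
\end{prop}

We prove this by the method of moments, after removing the peaks of the Fourier transform of $h$. The constant $e/2$ enters only in this removal, through the sharp Hausdorff--Young inequality.\\

To split the remaining frequencies, fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. For integers $l\geq0$ and $|\theta|\leq\pi$ put
$$\lambda_l:=2^{-l}\pi,\qquad\chi_l(\theta):=\chi(\theta/\lambda_l),\qquad w_l:=\chi_l-\chi_{l+1}.$$
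These are smooth functions on the circle. We have $\chi_0=1$, and $w_l$ is supported where $\lambda_l/2\leq|\theta|\leq2\lambda_l$.

\begin{prop}\label{prop2}
Let $A$ be a symmetric set of volume $V$, and suppose that $K/(4\lambda_l^2)\leq\min(V,V_0)$. Then
$$\|w_l\phi\|_*+\|w_l\psi\|_*\ll e^{-cK}.$$
\end{prop}

At these frequencies $\theta N_A$ fluctuates too much for the method of moments. We therefore apply Proposition \ref{prop1} to the differences between the counts in many slightly sheared copies of $A$. Exchangeable copies of a random variable were used by R\"ollin and Ross \cite{RR} to show that its law is smooth. Our argument is in the same spirit, with a different family of copies at each scale.

We also need a form of Carlson's inequality, which turns pointwise bounds into bounds for $\|\cdot\|_*$.

\begin{lemma}\label{carlson}
Let $w$ be $\chi_l$ or $w_l$, let $0<\delta\leq1$, and let $F$ be a random $C^1$ function on the circle. If $\E|F(\theta)|^2\leq\delta$ and $\E|F'(\theta)|^2\ll K\lambda_l^{-2}$ on the support of $w$, then $\E\|wF\|_*\ll K^{1/2}\delta^{1/4}$.
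\end{lemma}

\begin{proof}
Splitting the Fourier series at an integer $Q\geq1$, and using the Cauchy--Schwarz inequality and Parseval's identity, we have
$$\|u\|_*\ll Q^{1/2}\|u\|_2+Q^{-1/2}\|u'\|_2.$$
For $u=wF$ the hypotheses give $\E\|u\|_2^2\ll\lambda_l\delta$ and $\E\|u'\|_2^2\ll K/\lambda_l$. Take $Q=\lceil\lambda_l^{-1}\delta^{-1/2}\rceil$.
\end{proof}

We can now deduce Theorem \ref{thm1}. Let $J\geq0$ be the least integer with $4\lambda_J^2V\leq K$. Then $J\ll n$, and $1=\chi_J+\sum_{l<J}w_l$ gives
\begin{equation}\label{split}
\Delta(A)\leq\|\chi_J(\phi-\psi)\|_*+\sum_{l<J}\big(\|w_l\phi\|_*+\|w_l\psi\|_*\big).
\end{equation}
For $l<J$ we have $K/(4\lambda_l^2)<V\leq V_0$, so the sum is $\ll ne^{-cK}$ by Proposition \ref{prop2}. For the first term put
$$F(\theta):=e^{-i\lfloor V/2\rfloor\theta}\big(\phi(\theta)-\psi(\theta)\big),$$
and note that the exponential factor does not affect $\|\cdot\|_*$. Proposition \ref{prop1} with $h=\one_A$ gives $|F|\leq e^{-K}$ on the support of $\chi_J$. Both $N_A$ and the Poisson variable have mean $V/2$ and variance at most $V$ (see (\ref{variance}) below), so $|F'|\ll1+\sqrt V\ll\sqrt K/\lambda_J$. By Lemma \ref{carlson} the first term in (\ref{split}) is $\ll K^{1/2}e^{-K/2}$, and Theorem \ref{thm1} follows.

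For Theorem \ref{thm3}, let instead $J$ be the least integer with $\lambda_J\leq\pi/q$. Again $J\ll n$. The function $\chi_J\phi$ equals $1$ at $0$ and vanishes at the other multiples of $2\pi/q$ on the circle. Hence its Fourier coefficients sum to exactly $1/q$ over each residue class modulo $q$, and the sum in the theorem is at most $\sum_{l<J}\|w_l\phi\|_*$. For $l<J$ we have $K/(4\lambda_l^2)\leq nq^2$, so Proposition \ref{prop2} completes the proof.

\section{Proof of Proposition \ref{prop1}}

\subsection{Sketch of the proof}
Rogers' mean value formula expresses the $k$-th moment of $Sg$ as a sum over the rational subspaces of $\R^k$. The subspaces defined by equations $x_\ell=\pm x_m$ give exactly the moments of the Poisson model. The other terms need not be small. For example, the hyperplane $x_1+\dots+x_k=0$ contributes $\int\widehat g^{\,k}$. When $g$ is the normalized indicator of a ball of exponential volume and $k$ is large, this integral is huge because of the peak of $\widehat g$ at the origin.

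Below the volume $(e/2)^n$ the peaks of the Fourier transform have very small $L^2$ norm, so removing them hardly changes the distribution. We may then assume that $g$ is bounded and that $\widehat g$ is uniformly small. The main task is to use these two bounds together for an arbitrary subspace. A theorem on matroids divides the $k$ coordinates into two groups. We estimate the first group in terms of $g$ and the second in terms of $\widehat g$.

\subsection{Three tools}
Let $D\subset\R^k$ be a rational subspace of dimension $r\geq1$, and let $M=(M_{\ell m})$ be a $k\times r$ matrix whose columns form a basis of $D\cap\Z^k$. Put
$$I_D(g):=\int_{(\R^n)^r}\prod_{\ell=1}^kg\Big(\sum_{m=1}^rM_{\ell m}y_m\Big)\,dy_1\cdots dy_r.$$
The first tool is Rogers' formula \cite{Rog55}, in the form given in \cite[Sections 1 and 2]{SS2}. The statement on convergence is due to Schmidt \cite{Sch2}.

\begin{lemma}[Rogers]\label{rogers}
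Let $1\leq k<n$ and let $g\geq0$ be a Borel function. Then
$$\E(Sg)^k=\sum_DI_D(g),$$
where $D$ runs over the rational subspaces of $\R^k$ contained in no coordinate hyperplane. The formula also holds for real $g$ if its two sides are finite for $|g|$, in particular for Schwartz functions.
\end{lemma}

The case $k=1$ is Siegel's formula. When $k=2$, the line spanned by a primitive vector $(a,\pm b)$ with $a,b\geq1$ contributes at most $(ab)^{-n/2}\|g\|_2^2$. Hence, for real $f\in L^1\cap L^2$,
\begin{equation}\label{variance}
\E Sf=\int f,\qquad\Var Sf\leq2\zeta(n/2)^2\|f\|_2^2\leq3\|f\|_2^2.
\end{equation}

The second tool is the sharp Hausdorff--Young inequality \cite{Bec}.

\begin{lemma}[Beckner]\label{beckner}
If $1<p\leq2$ and $1/p+1/p'=1$, then
$$\|\widehat f\|_{p'}\leq\kappa_p^n\|f\|_p,\qquad\kappa_p:=\big(p^{1/p}/p'^{\,1/p'}\big)^{1/2}.$$
\end{lemma}

Since $\kappa_{3/2}^6=3/4$, Fourier inversion and Lemma \ref{beckner} show that, for a symmetric set $W$ of volume $U$ and any $z\in\R^n$,
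\begin{equation}\label{young}
\iint\one_W(x)\one_W(y)\one_W(\pm x\pm y+z)\,dx\,dy\leq\|\widehat{\one_W}\|_3^3\leq(3/4)^{n/2}U^2.
\end{equation}
An estimate of this kind already underlies Rogers' proof of (\ref{rogerslaw}).

The third tool is combinatorial. For $T\subset\{1,\dots,k\}$ let $\rk T$ be the rank of the rows of $M$ indexed by $T$. The set $T$ is \emph{independent} if $\rk T=|T|$, and a \emph{basis} is an independent set of size $r$. We say that a basis $B$ is \emph{adapted} to $T$ if $|B\cap T|=\rk T$.

\begin{lemma}\label{union}
Let $t\geq1$ and $m_1,\dots,m_k\geq0$ be integers. There are bases $B_1,\dots,B_t$ such that the following holds for every $T$ that minimizes
\begin{equation}\label{minmax}
t\rk T+\sum_{\ell\notin T}m_\ell.
\end{equation}
All the $B_s$ are adapted to $T$, each $\ell\in T$ lies in at most $m_\ell$ of them, and each $\ell\notin T$ lies in at least $m_\ell$ of them.
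\end{lemma}

\begin{proof}
Apply the matroid union theorem of Edmonds and Nash-Williams \cite[Chapter 42]{Schr} to the matrix in which row $\ell$ is repeated $m_\ell$ times. It states that the minimum of (\ref{minmax}) equals the maximum of $\sum_s|X_s|$ over independent sets $X_1,\dots,X_t$ such that each $\ell$ lies in at most $m_\ell$ of them.

Fix a maximizing family. If $T$ is a minimizer, equality forces $|X_s\cap T|=\rk T$ for every $s$, and it forces each $\ell\notin T$ to lie in exactly $m_\ell$ of the sets. Extend each $X_s$ to a basis $B_s$. This adds no element of $T$, since the rows in $X_s\cap T$ span those in $T$.
\end{proof}

\subsection{A bound for every term of Rogers' formula}
For a set $C$ of $r$ rows, let $d(C)$ be the absolute value of the corresponding minor of $M$. It is a positive integer if $C$ is a basis, and zero otherwise.

Call $T$ \emph{tight} if it minimizes $2\rk T-|T|$. Lemma \ref{union} with $t=2$ and all $m_\ell=1$ gives two bases $B,B'$, adapted to every tight set $T$, such that for every such $T$
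\begin{equation}\label{pair}
B\cap B'\cap T=\emptyset,\qquad B\cup B'\cup T=\{1,\dots,k\}.
\end{equation}
We fix one such pair for each $D$. The subspace $D$ is given by equations
\begin{equation}\label{tableau}
x_j=\sum_{b\in B}a_{jb}x_b\qquad(j\notin B).
\end{equation}
By Cramer's rule $|a_{jb}|=d(B-b+j)/d(B)$, where $B-b+j$ denotes $(B\setminus\{b\})\cup\{j\}$. A change of variables gives
\begin{equation}\label{ID}
I_D(g)=d(B)^{-n}\int\prod_{\ell=1}^kg(x_\ell)\prod_{b\in B}dx_b,
\end{equation}
where now $x_\ell\in\R^n$ and the $x_j$ are defined by (\ref{tableau}). We define the height of $D$ by
$$H(D):=\max\Big(d(B),\max_{b\in B,\,j\notin B}d(B-b+j)\Big).$$
The subspace is determined by $B$, $d(B)$ and the integers $d(B)a_{jb}$. Therefore, for integers $H\geq1$,
\begin{equation}\label{count}
\#\{D:H(D)=H\}\leq2^kH(2H+1)^{\lfloor k^2/4\rfloor}\leq(3H)^{k^2}.
\end{equation}

The proof of the next lemma uses two ideas from the theory of Brascamp--Lieb inequalities: averaging over bases, and splitting along a critical set (see Barthe \cite{Bar} and Carlen, Lieb and Loss \cite{CLL}). In addition, we take the Fourier transform on one side of the splitting.

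\begin{lemma}\label{term}
Let $g$ be a Schwartz function with $\|g\|_2,\|g\|_\infty,\|\widehat g\|_\infty\leq1$. Then
\begin{equation}\label{decay}
|I_D(g)|\leq H(D)^{-n/(2k)}.
\end{equation}
If $B\cap B'\neq\emptyset$, then also $|I_D(g)|\leq\|\widehat g\|_\infty$.
\end{lemma}

\begin{proof}
Let $T$ be a tight set. Since $B$ is adapted to $T$,
\begin{equation}\label{triangular}
a_{jb}=0\qquad(j\in T\setminus B,\ b\in B\setminus T).
\end{equation}
In (\ref{ID}), write $g(x_j)=\int\widehat g(\xi_j)e^{2\pi i\xi_j\cdot x_j}d\xi_j$ for each $j\notin B\cup T$, and then integrate over the $x_b$ with $b\in B\setminus T$. The remaining variables are $x=(x_b)_{b\in B\cap T}$ and $\xi=(\xi_j)_{j\notin B\cup T}$. We obtain
\begin{equation}\label{mixed}
I_D(g)=d(B)^{-n}\iint\Phi(x)\Psi(\xi)\exp\Big(2\pi i\sum_{\substack{b\in B\cap T\\ j\notin B\cup T}}a_{jb}\,\xi_j\cdot x_b\Big)\,dx\,d\xi,
\end{equation}
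where
$$\Phi(x):=\prod_{\ell\in T}g(x_\ell),\qquad\Psi(\xi):=\prod_{\ell\notin T}\widehat g(\xi_\ell),$$
and $\xi_b:=-\sum_{j\notin B\cup T}a_{jb}\xi_j$ for $b\in B\setminus T$. Empty products equal $1$, and an integral over no variables equals its integrand.

For a basis $C$ adapted to $T$, put
$$\Phi_C(x):=\prod_{\ell\in C\cap T}|g(x_\ell)|,\qquad\Psi_C(\xi):=\prod_{\ell\notin C\cup T}|\widehat g(\xi_\ell)|.$$
The determinant of the matrix $(a_{jb})_{j\in C\setminus B,\,b\in B\setminus C}$ has absolute value $d(C)/d(B)$. By (\ref{triangular}) this matrix is block triangular. Its two diagonal blocks, with indices inside and outside $T$, are square because $|C\cap T|=|B\cap T|$. Up to sign, the $n$-th powers of their determinants are the Jacobians of the maps $x\mapsto(x_\ell)_{\ell\in C\cap T}$ and $\xi\mapsto(\xi_\ell)_{\ell\notin C\cup T}$. Since $\|\widehat g\|_2=\|g\|_2\leq1$, it follows that
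\begin{equation}\label{jacobian}
\|\Phi_C\|_2\|\Psi_C\|_2\leq\big(d(C)/d(B)\big)^{-n/2}.
\end{equation}

By (\ref{pair}) and the bounds $|g|,|\widehat g|\leq1$, we have
\begin{equation}\label{two}
|\Phi|\leq\Phi_B\Phi_{B'},\qquad|\Psi|\leq\Psi_B\Psi_{B'}.
\end{equation}
If $\ell\in B\cap B'$, then $\ell\notin T$, and the factor $\widehat g(\xi_\ell)$ of $\Psi$ occurs in neither $\Psi_B$ nor $\Psi_{B'}$. The second inequality in (\ref{two}) then improves by a factor $\|\widehat g\|_\infty$. The Cauchy--Schwarz inequality and (\ref{jacobian}) give
$$|I_D(g)|\leq\|\widehat g\|_\infty\big(d(B)d(B')\big)^{-n/2}\leq\|\widehat g\|_\infty,$$
which is the last assertion of the lemma.

To prove (\ref{decay}), choose a basis $C$ with $d(C)=H(D)$, equal to $B$ or of the form $B-b+j$. There are two cases.

\emph{Case 1: $C$ is adapted to every tight set.} We use Lemma \ref{union} with $t=2k-1$ and $m_\ell=k-\one_C(\ell)$. The quantity (\ref{minmax}) becomes
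$$k\big(2\rk T-|T|\big)+k^2-r-\big(\rk T-|C\cap T|\big).$$
The last bracket lies between $0$ and $k$ for every $T$, and it vanishes when $T$ is tight. As $2\rk T-|T|$ is an integer, every tight set is a minimizer. Fix a tight $T$ and add $C$ to the resulting family. We get $2k$ bases $B_s$ adapted to $T$, such that each $\ell\in T$ lies in at most $k$ of them and each $\ell\notin T$ is missed by at most $k$ of them. Thus
$$|\Phi|\leq\prod_{s=1}^{2k}\Phi_{B_s}^{1/k},\qquad|\Psi|\leq\prod_{s=1}^{2k}\Psi_{B_s}^{1/k}.$$
By (\ref{mixed}), H\"older's inequality and (\ref{jacobian}),
$$|I_D(g)|\leq d(B)^{-n}\prod_{s=1}^{2k}\big(\|\Phi_{B_s}\|_2\|\Psi_{B_s}\|_2\big)^{1/k}\leq\prod_{s=1}^{2k}d(B_s)^{-n/(2k)}.$$
Every $d(B_s)$ is at least $1$, and one of them equals $H(D)$. This proves (\ref{decay}).

\emph{Case 2: $C$ is not adapted to some tight set $T$.} Then $C=B-b+j$ and $|C\cap T|<\rk T=|B\cap T|$, so $b\in T$ and $j\notin T$. We use (\ref{mixed}) with this $T$, and freeze the variables $x',\xi'$ other than $x_b,\xi_j$. The oscillating factor is then $e^{2\pi ia_{jb}\xi_j\cdot x_b}$ times a unimodular function of $x_b$ and a unimodular function of $\xi_j$. By Plancherel's theorem, the integral over $x_b$ and $\xi_j$ has absolute value at most
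$$|a_{jb}|^{-n/2}\|\Phi(\cdot,x')\|_2\|\Psi(\cdot,\xi')\|_2.$$
In (\ref{two}), bound the factor $|g(x_b)|$ of $\Phi_B$ by $1$. What remains of $\Phi_B$ is a function of $x'$ with $L^2$ norm at most $1$. The Cauchy--Schwarz inequality therefore gives
$$\int\|\Phi(\cdot,x')\|_2\,dx'\leq\|\Phi_{B'}\|_2.$$
Bounding $|\widehat g(\xi_j)|$ by $1$ gives the same inequality for $\Psi$. By (\ref{jacobian}),
$$|I_D(g)|\leq\big(|a_{jb}|d(B)d(B')\big)^{-n/2}=\big(d(C)d(B')\big)^{-n/2}\leq H(D)^{-n/2}.\qedhere$$
\end{proof}

\subsection{The moments}
In this subsection $f$ is a real multiple of a function $h$ as in Proposition \ref{prop1}, with
\begin{equation}\label{normal}
\|f\|_2\leq\tfrac12,\qquad\|f\|_\infty\leq\tfrac12.
\end{equation}
Put $W:=\{h\neq0\}$. We assume $U=\vol W>0$, and note that $f^2\leq\one_W/U$.

\begin{lemma}\label{truncation}
There is $\gamma>0$, depending only on $\varepsilon$, such that the following holds with $\eta:=e^{-\gamma n}$. There exists a real even Schwartz function $g$ with
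$$\|f-g\|_2\leq\eta,\qquad\|\widehat g\|_\infty\leq\eta,\qquad\|g\|_\infty\leq\|f\|_\infty+\eta.$$
\end{lemma}

\begin{proof}
Write $1/p=1/2+s$ with $s>0$ small. Taylor's formula gives $\log\kappa_p=-s\log(e/2)+O(s^2)$. We can therefore fix $s=s(\varepsilon)$ so that
$$\kappa_p(e/2-\varepsilon)^s=e^{-2\gamma}$$
with $\gamma>0$. Since $\|f\|_p\leq U^s\|f\|_2$, Lemma \ref{beckner} gives $\|\widehat f\|_{p'}\leq\eta^2$.

Let $u:=\widehat f\,\one_{\{|\widehat f|>\eta\}}$, which is real and even. As $p'>2$, for $m=1,2$ we have
$$\int|u|^m\leq\eta^{m-p'}\|\widehat f\|_{p'}^{p'}\leq\eta^{m+2}.$$
Hence $g_0:=f-\widehat u$ satisfies $\|f-g_0\|_2\leq\eta^2$ and $\|f-g_0\|_\infty\leq\eta$. Its Fourier transform is $\widehat f-u$, which is bounded by $\eta$.

Finally let $G_\tau(x):=e^{-\pi\tau|x|^2}$ and $g:=G_\tau\cdot(g_0*\widehat{G_\tau})$. This is a real even Schwartz function. Since $0\leq G_\tau\leq1$ and $\widehat{G_\tau}$ is a probability density, we have $\|g\|_\infty\leq\|g_0\|_\infty$ and $\|\widehat g\|_\infty\leq\|\widehat{g_0}\|_\infty$. Moreover $g\to g_0$ in $L^2$ as $\tau\to0$, so it suffices to take $\tau$ small.
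\end{proof}

This function $g$ satisfies the hypotheses of Lemma \ref{term}. We compare $Sg$ with the following model. Let $\Pi$ be a Poisson point process of intensity $\frac12$ on $\R^n$, and for bounded real $u\in L^1$ put $Yu:=2\sum_{x\in\Pi}u(x)$. Then
\begin{equation}\label{campbell}
\E e^{zYu}=\exp\Big(\frac12\int(e^{2zu}-1)\Big)\qquad(z\in\mathbb C),
\end{equation}
so the $m$-th cumulant of $Yu$ is $2^{m-1}\int u^m$.

\begin{lemma}\label{moments}
Let $g$ be as in Lemma \ref{truncation}. For $1\leq k\leq\frac13n^{1/3}$ we have
$$\big|\E(Sg)^k-\E(Yg)^k\big|\leq\exp\big(-\tfrac12n^{2/3}\big).$$
\end{lemma}

\begin{proof}
Call $D$ \emph{diagonal} if there are signs $\sigma_\ell=\pm1$ and a partition of $\{1,\dots,k\}$ such that $D$ consists of the vectors for which $\sigma_\ell x_\ell$ is constant on each block. A block of size $m$ allows $2^{m-1}$ choices of signs, up to a common sign. Since $g$ is even, the diagonal subspaces contribute
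$$\sum_{\text{partitions}}\ \prod_{\text{blocks }P}2^{|P|-1}\int g^{|P|}=\E(Yg)^k$$
to the formula of Lemma \ref{rogers}. It remains to bound the other terms.

By (\ref{count}) and (\ref{decay}), the subspaces with $H(D)\geq2$ contribute at most
\begin{equation}\label{high}
\sum_{H\geq2}H^{3k^2-n/(2k)}\leq2^{-n/(4k)}\leq2^{-3n^{2/3}/4}.
\end{equation}
Here we used $3H\leq H^3$ and $3\leq3k^2\leq n/(8k)$.

There are at most $3^{k^2}$ subspaces with $H(D)=1$. We claim that each non-diagonal one satisfies
\begin{equation}\label{low}
|I_D(g)|\leq3\eta+(3/4)^{n/4}.
\end{equation}
If $B\cap B'\neq\emptyset$, this follows from Lemma \ref{term}. Suppose then that $B$ and $B'$ are disjoint. We have $d(B)=1$ and all $a_{jb}\in\{0,\pm1\}$. No equation in (\ref{tableau}) has only zero coefficients, since $D$ lies in no coordinate hyperplane. As $D$ is not diagonal, some equation has two non-zero coefficients, say $a_{jb}$ and $a_{jb'}$.

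In the variables of (\ref{ID}), the functions
$$G:=\prod_{\ell\in B}|g(x_\ell)|,\qquad G':=\prod_{\ell\in B'}|g(x_\ell)|$$
have $L^2$ norm at most $1$. The integrand in (\ref{ID}) is bounded by $GG'$, and by $GG'|g(x_j)|$ if $j\notin B'$. We split the integral according to whether $x_j\in W$.

Consider first the region $x_j\notin W$, and recall that $\|g\one_{W^c}\|_2\leq\|f-g\|_2\leq\eta$. If $j\in B'$, then $G'$ has $L^2$ norm at most $\eta$ on this region. If $j\notin B'$, the same is true of $G|g(x_j)|$: bound $|g(x_b)|$ by $1$, and use $x_j$ as a variable in place of $x_b$. In both cases the region contributes at most $\eta$, by the Cauchy--Schwarz inequality.

The region $x_j\in W$ contributes at most $\|G\,\one_W(x_j)\|_2$. Replacing $g(x_b)g(x_{b'})$ by $f(x_b)f(x_{b'})$ changes this norm by at most $2\eta$. After the replacement, we use $f^2\leq\one_W/U$ and integrate first over $x_b,x_{b'}$ by means of (\ref{young}). The resulting norm is at most $(3/4)^{n/4}$, which proves (\ref{low}).

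Since $3^{k^2}=e^{o(n)}$, the terms (\ref{low}) have an exponentially small sum. Together with (\ref{high}) and $\frac34\log2>\frac12$, this proves the lemma.
\end{proof}

\subsection{End of the proof}
We may assume $U>0$. Put $t:=\sqrt K$ and $f:=\theta h/(2t)$. The hypotheses of the proposition imply (\ref{normal}). By (\ref{campbell}), we have to show that
\begin{equation}\label{goal}
\big|\E e^{itSf}-\E e^{itYf}\big|\leq e^{-K}.
\end{equation}
Let $g$ be given by Lemma \ref{truncation}. The variables $S(f-g)$ and $Y(f-g)$ have the same mean, and both have variance at most $3\eta^2$. Hence the left side of (\ref{goal}) is at most
$$\big|\E e^{itSg}-\E e^{itYg}\big|+4t\eta.$$
Let $k$ be the largest even integer not exceeding $\frac13n^{1/3}$. For real $y$ we have $|e^{iy}-\sum_{m<k}(iy)^m/m!|\leq y^k/k!$. Applying Lemma \ref{moments} to the moments of order at most $k$, we get
$$\big|\E e^{itSg}-\E e^{itYg}\big|\leq\exp\big(t-\tfrac12n^{2/3}\big)+\frac2{k!}\E(tYg)^k.$$

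To bound the last term, note that
$$t\|g\|_\infty\leq\frac\pi2+t\eta\leq2,\qquad\Big|\int g\Big|=|\widehat g(0)|\leq\eta,\qquad\|g\|_2\leq1.$$
Thus (\ref{campbell}) gives $\E\exp(\pm e\,t\,Yg)\leq e^{C_1K}$, where $C_1>0$ is an absolute constant that does not depend on $c_0$. Since $y^k/k!\leq e^{-k}\exp(e|y|)$, the left side of (\ref{goal}) is at most
$$4t\eta+\exp\big(t-\tfrac12n^{2/3}\big)+4e^{-k+C_1K}.$$
Choose $c_0:=1/(4C_1+4)$. Then $-k+C_1K\leq-K-\frac1{12}n^{1/3}+2$, and (\ref{goal}) follows for large $n$.

\section{Proof of Proposition \ref{prop2}}

Write $\lambda:=\lambda_l$ and $R:=K/(4\lambda^2)$, so that $R\leq\min(V,V_0)$. We first construct exponentially many images of $A$ whose mutual distances are all comparable to $R$.

\begin{lemma}\label{shears}
Let $A$ be a symmetric set of volume $V$, and let $0<R\leq V$. There are $m:=2^{n-1}$ images $A_1,\dots,A_m$ of $A$ under $\mathrm{SL}_n(\R)$ such that
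$$R/4\leq\vol(A_s\triangle A_t)\leq R\qquad(s\neq t).$$
\end{lemma}

\begin{proof}
For $u\in\R^{n-1}$ let $\tau_u$ be the shear $(y,z)\mapsto(y+zu,z)$ of $\R^{n-1}\times\R$, and put
$$\varrho(u):=\vol(A\triangle\tau_uA).$$
The shears preserve volume and satisfy $\tau_{u+v}=\tau_u\tau_v$. Hence $\varrho$ is even and subadditive, and $\vol(\tau_uA\triangle\tau_vA)=\varrho(u-v)$.

The function $\varrho$ is continuous, as one sees by approximating $\one_A$ in $L^1$ by continuous functions of compact support. Moreover $\varrho(u)\to2V$ as $|u|\to\infty$. Indeed, $A$ can be approximated in measure by compact sets disjoint from the hyperplane $z=0$, and such a set is disjoint from its image under $\tau_u$ when $|u|$ is large.

It follows that $\Omega:=\{u:\varrho(u)<R/4\}$ is a bounded open neighborhood of the origin. Its dilate $2\Omega$ has measure $m$ times that of $\Omega$, so it cannot be covered by fewer than $m$ translates of $\Omega$. We can therefore choose $u_1,\dots,u_m\in2\Omega$, one after another, with $u_s\notin u_t+\Omega$ for $t<s$. For $s\neq t$ we then have
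$$R/4\leq\varrho(u_s-u_t)\leq2\varrho(u_s/2)+2\varrho(u_t/2)<R.$$
Take $A_s:=\tau_{u_s}A$.
\end{proof}

Put $N_s:=N_{A_s}$ and
$$F(\theta):=\frac1m\sum_{s=1}^me^{i\theta(N_s-N_1)}.$$
By invariance each $N_s$ has the same law as $N_A$, so $\phi(\theta)=\E\big[e^{i\theta N_1}F(\theta)\big]$. Since $N_1$ is an integer, multiplication by $e^{i\theta N_1}$ only shifts the Fourier coefficients. The triangle inequality therefore gives
\begin{equation}\label{shift}
\|w_l\phi\|_*\leq\E\|w_lF\|_*.
\end{equation}
The right side involves only differences of counts, which we can control.

For $s\neq t$ we have $N_s-N_t=\frac12Sh$, where $h:=\one_{A_s}-\one_{A_t}$ is even, has integral zero, and takes values in $\{0,\pm1\}$. The volume $U$ of $\{h\neq0\}$ lies between $R/4$ and $R\leq V_0$. For $\theta$ in the support of $w_l$ we have $\lambda/2\leq|\theta|\leq\min(2\lambda,\pi)$, and so
$$K/64\leq\theta^2U\leq K.$$
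Thus Proposition \ref{prop1} applies. Since $1-\cos\theta\geq2\theta^2/\pi^2$, it yields
$$\big|\E e^{i\theta(N_s-N_t)}\big|\leq\exp\Big(-\frac U2(1-\cos\theta)\Big)+e^{-K}\leq2e^{-K/(64\pi^2)}.$$
Expanding the square, as in van der Corput's inequality, we obtain
$$\E|F(\theta)|^2\leq\frac1m+2e^{-K/(64\pi^2)}\leq3e^{-K/(64\pi^2)}.$$
Moreover, by (\ref{variance}),
$$\E|F'(\theta)|^2\leq\max_s\E(N_s-N_1)^2\leq R\leq K\lambda^{-2}.$$
Lemma \ref{carlson} and (\ref{shift}) now give $\|w_l\phi\|_*\ll K^{1/2}e^{-K/(256\pi^2)}\ll e^{-cK}$.

For $\psi$ we repeat the argument with $N_s:=\#(\Pi\cap A_s)$. Each of these variables has characteristic function $\psi$. The difference $N_s-N_t$ has mean zero and variance $U/2$, and by (\ref{campbell}) its characteristic function is exactly the main term in Proposition \ref{prop1}. All the estimates above therefore hold, and the proposition is proved.

\section{Proof of Theorem \ref{thm2}}

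We show that a positive proportion of the variance comes from a region that the dual lattice $L^*$ almost never meets. The typical fluctuations of $N_{A_n}$ are then smaller than those of the Poisson law.

Write $S^\circ f:=Sf-\int f$. By (\ref{variance}), $S^\circ$ extends by continuity to all real even $f\in L^2$, with
\begin{equation}\label{L2}
\E(S^\circ f)^2\leq(2+o(1))\|f\|_2^2.
\end{equation}
For Schwartz functions, Poisson summation says that $S^\circ f$ evaluated at $L$ equals $S^\circ\widehat f$ evaluated at $L^*$. The lattice $L^*$ has the same law as $L$. By density, $S^\circ f$ and $S^\circ\widehat f$ have the same law for every real even $f\in L^2$.

Let $A=A_n$ have radius $\rho$ and volume $V$, and put $f:=V^{-1/2}\one_A$. Then
$$Z_n:=\frac{N_A-V/2}{\sqrt{V/2}}=\frac{S^\circ f}{\sqrt2}.$$
Put $\nu:=n/2$, fix $a>1$ with $ae/2<e/2+\varepsilon$, and let $\mathcal B$ be the ball of radius $a\nu/(2\pi\rho)$ centered at the origin. Stirling's formula gives $(V\vol\mathcal B)^{1/n}\to ae/2$, so $\vol\mathcal B\to0$. Consequently
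\begin{equation}\label{rare}
\E\big|S^\circ(\widehat f\,\one_{\mathcal B})\big|\leq2\|\widehat f\,\one_{\mathcal B}\|_1\leq2(\vol\mathcal B)^{1/2}\longrightarrow0.
\end{equation}

On the other hand $\widehat{\one_A}(\xi)=(\rho/|\xi|)^\nu J_\nu(2\pi\rho|\xi|)$, where $J_\nu$ is the Bessel function. In polar coordinates this gives
$$\int_{\mathcal B}\widehat f^{\,2}=2\nu\int_0^aJ_\nu(\nu x)^2\,\frac{dx}x.$$
Debye's formula \cite[Section 8.41]{Wat} states that, uniformly for $x$ in compact subsets of $(1,\infty)$,
$$J_\nu(\nu x)=\Big(\frac2{\pi\nu\sqrt{x^2-1}}\Big)^{1/2}\Big(\cos\Big(\nu\omega(x)-\frac\pi4\Big)+o(1)\Big),$$
where $\omega(x):=\sqrt{x^2-1}-\arccos(1/x)$. Since $\omega'>0$, the Riemann--Lebesgue lemma gives
$$\liminf_{n\to\infty}\int_{\mathcal B}\widehat f^{\,2}\geq\frac2\pi\int_1^a\frac{dx}{x\sqrt{x^2-1}}=\frac2\pi\arccos\frac1a.$$
As $\|\widehat f\|_2=1$, it follows from (\ref{L2}) that
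\begin{equation}\label{deficit}
\limsup_{n\to\infty}\ \frac12\,\E\big(S^\circ(\widehat f\,\one_{\mathcal B^c})\big)^2\leq1-\frac2\pi\arccos\frac1a<1.
\end{equation}

By (\ref{rare}), (\ref{deficit}) and Fatou's lemma, every subsequential limit law of $Z_n$ has second moment less than $1$. If $\Delta(A_n)\to0$ along a subsequence, then $Z_n$ would converge along it to a standard Gaussian, because $V\to\infty$. This contradiction proves the theorem.

\end{document}
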